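\documentclass{amsart}

\usepackage{amsthm,amssymb,enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Ss}{\mathbf{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Topological Change with Arbitrary Singularities]{Topological Change in Mean Curvature Flow\\ with Arbitrary Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a smooth, closed hypersurface move by level set flow in an $(n+1)$-dimensional Riemannian manifold. We prove that a class in the $k^{\rm th}$ homotopy group of the complement can die only if there is a singularity whose Gaussian density is at least that of a shrinking $k$-sphere. Nothing is assumed about the dimension, the sign of the mean curvature, or the type of the singularities. We deduce sharp lower bounds for the entropy of a closed hypersurface of $\RR^{n+1}$ in terms of its homology. We also deduce that a closed, connected hypersurface whose entropy is at most that of $\Ss^{n-1}\times\RR$ is smoothly isotopic to a round sphere, which was known for $n\le5$.
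\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a closed region with smooth, compact boundary $M$ in a complete $(n+1)$-dimensional Riemannian manifold $N$ whose Ricci curvature is bounded below, and let $K(t)$ be its evolution under level set flow. When the topology of $K(t)^c$ changes, one would like to know how severe the responsible singularity has to be. White~\cite{W13} settled this for mean convex $K$. He proved that if a $k$-sphere in $K(a)^c$ contracts in $K(b)^c$ but not in $K(a)^c$, then between those times there is a singularity of Gaussian density at least $d_k$, the density of a shrinking $k$-sphere in $\RR^{k+1}$. Here we prove the same bound for every $K$.

In general the sets $K(t)^c$ are not nested, so we work in spacetime. Let
\[
  W=\{(x,t): t\ge0,\ x\notin K(t)\},
\]
let $W[a,b]$ be the part of $W$ with $a\le t\le b$, and let $W[a]=K(a)^c\times\{a\}$. If $K$ is mean convex, then $(W[a,b],W[a])$ is homotopy equivalent to $(K(b)^c,K(a)^c)$. Our main theorem has the following consequence:

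\begin{theorem}\label{intro-main}
Let $0\le a<b$ and $1\le k\le n$. Suppose some map of $\Ss^k$ into $W[a]$ is contractible in $W[a,b]$ but not in $W[a]$. Then there is an integral Brakke flow, starting from $M$ and supported in $\partial W$, that has a singularity of Gaussian density $\ge d_k$ at some time $t\in[a,b)$.
\end{theorem}

The main theorem itself (Theorem~\ref{main}) says that if all densities in $[a,b)$ are less than $d_{m-1}$, then $(W[a,b],W[a])$ is $m$-connected. The flow may fatten, and the times $a$ and $b$ may be singular. The tangent flows may be arbitrary shrinkers, including singular ones and static minimal cones. The constant is sharp already for mean convex flows: a thin tube around a round $\Ss^{n-k}$ in $\RR^{n+1}$ loses a $k$-sphere in its complement, and its singularities have density exactly $d_k$ \cite[\S1]{W13}.

Since $K$ is arbitrary, we may take it to be the complement of a thin neighborhood of a hypersurface. This gives information about the hypersurface itself (Theorem~\ref{track}), and leads to two results about the Colding--Minicozzi entropy $\Ee$. In both, $n\ge2$ and $M$ is a smooth, closed, connected, embedded hypersurface of $\RR^{n+1}$.

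\begin{theorem}\label{intro-homology}
If $H_j(M;\mathbf Z)\ne0$ for some $0<j<n$, then
\[
   \Ee(M)>d_{\max\{j,\,n-j\}}.
\]
For all $n$ and $j$, the right side is the infimum of the entropies of such $M$.
\end{theorem}

\begin{theorem}\label{intro-schoenflies}
If $\Ee(M)\le d_{n-1}$, then $M$ is smoothly isotopic to a round sphere.
\end{theorem}

We now describe earlier work. White's theorem required $n<7$ or $N=\RR^{n+1}$, and Haslhofer and Hershkovits~\cite{HH} removed that restriction. For flows that need not be mean convex, White~\cite{W95} showed that the pair $(W[a,b],W[a])$ is always $1$-connected, and \cite{W13} mentions analogs of its theorems in $\RR^3$ and $\RR^4$ due to Ilmanen and White. Recent progress concerns flows all of whose singularities are cylindrical. Sun, Wang, and Xue~\cite{SWX} treated nondegenerate singularities; see also Sz\'ekelyhidi~\cite{Sz}. Bamler, Schulze, and Wang~\cite{BSW}, using Bamler and Lai's proof of the mean convex neighborhood conjecture, showed that such a flow is topologically a finite sequence of surgeries of the expected indices. In high dimensions it is not known that noncylindrical singularities can be perturbed away, so those results do not reach general flows.

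Hershkovits and White~\cite{HW19} proved sharp entropy bounds in terms of homology for closed self-shrinkers. Theorem~\ref{intro-homology} is the counterpart for arbitrary closed hypersurfaces. Theorem~\ref{intro-schoenflies} is due to Bernstein and Wang~\cite{BW17,BW22} for $n=2,3$, and to Chodosh, Mantoulidis, and Schulze~\cite{CMS} for $n=4,5$. In higher dimensions, the results of \cite{BW18} and \cite{CMS} are conditional on unproved hypotheses about low-entropy shrinkers and minimal cones. We prove Theorem~\ref{intro-schoenflies} for $n\ge5$ and quote the remaining cases.

Our proof uses White's theorem, and does not give a new proof of it. We stretch the time axis by a large factor and sweep out most of $W[a,b]$ by a hypersurface of $N\times\RR$ that moves by mean curvature plus a strong upward drift. This auxiliary flow is mean convex in a suitable metric, whatever $K$ is. So its singularities are cylindrical and White's theorem applies to it. Near its leading edge it is close to a smooth graph and has no singularities. Behind that edge it is close to the product of the original flow with a line, and its densities are controlled by those of the original flow.

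Several ingredients come from elsewhere. The drift is that of Ilmanen's elliptic regularization~\cite{I94}. Resolving a singular flow by a smooth flow of complete graphs is an idea of S\'aez Trumper and Schn\"urer~\cite{SS}, extended to general domains by Maurer~\cite{Ma}. Auxiliary mean convex flows were used to bound the densities of cones and shrinkers in \cite{IW} and \cite{HW19}.

The conclusion of the main theorem is homotopy-theoretic. We do not obtain, for general singularities, a smooth decomposition into surgeries like the one in \cite{BSW}. Nor do we identify the tangent flow at the singularity in Theorem~\ref{intro-main}.

\section{Preliminaries}\label{prelim}

Until Section~\ref{track-section} we take $N$ to be closed. Remark~\ref{noncompact} explains why that suffices.

Choose a Morse function $\phi:N\to(-\infty,1)$ with $K=\{\phi\le0\}$, and choose $s_0>0$, so that $\phi$ has no critical values in $[-3s_0,3s_0]$. Let $u:N\times[0,\infty)\to\RR$ be the viscosity solution of the level set equation with $u(\cdot,0)=\phi$ \cite{ES,CGG,I92}. Then $W=\{u>0\}$. We write $\partial W$ for its boundary in $N\times[0,\infty)$.

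A {\em weak set flow} is a closed subset of spacetime that avoids every compact smooth flow from which it is disjoint when that smooth flow starts; see \cite{HW-avoid}. Properly embedded smooth flows and spacetime supports of integral Brakke flows are examples. So are the sets $\{u=s\}\times\RR$, because $u$ also solves the level set equation on $N\times\RR$. Since $N\times\RR$ has bounded geometry, White's avoidance principle for noncompact flows gives:

\begin{proposition}[\cite{W24}]\label{avoidance}
Two weak set flows in $N\times\RR$ that are initially a positive distance apart remain disjoint.
\end{proposition}

In particular, if $I$ is a closed interval, then
\begin{equation}\label{stay}
\text{a Brakke flow that starts in $\{\phi\in I\}\times\RR$ stays in $\{u\in I\}\times\RR$.}
\end{equation}

\begin{proposition}[\cite{W95}]\label{timelike}
Each point of $\{u>s\}$ is joined to time $0$ by a path of the form $t\mapsto(x(t),t)$ in $\{u>s\}$. The same holds for $\{u<s\}$.
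\end{proposition}

All Brakke flows in this paper are integral, and they are allowed to vanish suddenly. Those in $N\times\RR$ will have uniformly bounded area in slabs of height $1$, on bounded time intervals. We use Ilmanen's compactness theorem~\cite{I94} and Brakke's theorem~\cite{Br} that the mean curvature vector $H$ is almost everywhere perpendicular to the tangent plane.

Embed $N$ isometrically in a Euclidean space. For a $d$-dimensional flow $\mu_t$ in $N$ or in $N\times\RR$, put
\[
  \rho_{y,\tau}(p)=(4\pi\tau)^{-d/2}e^{-|p-y|^2/4\tau},\qquad
  \Phi(\mu_t;y,\tau)=\int\rho_{y,\tau}\,d\mu_t .
\]
Huisken's monotonicity formula (see \cite[\S11]{W97}) states that
\begin{equation}\label{huisken}
  \Phi(\mu_t;y,\tau)\le e^{C(t-t')}\,\Phi(\mu_{t'};y,\tau+t-t')\qquad(t'\le t).
\end{equation}
For $t>0$, the Gaussian density is $\Theta_\mu(y,t)=\lim_{r\to0}\Phi(\mu_{t-r^2};y,r^2)$. It is upper semicontinuous in the point and in the flow. It is at least $1$ on the spacetime support and is $0$ elsewhere. By \cite{St}, the densities $d_k$ of the shrinking cylinders $\Ss^k\times\RR^{d-k}$ satisfy $2>d_1>d_2>\dots>1$.

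Let $\Bb$ be the set of Brakke flows $\mu$ in $N$ with $\mu_0=\HH^n\llcorner M$ whose spacetime support lies in $\partial W$. Lemma~\ref{wall} will show that some $\mu\in\Bb$ has support equal to $\partial W$. The next two propositions, as well as Proposition~\ref{timelike}, are proved in the appendix.

\begin{proposition}\label{support}
Let $\mu$ be a $d$-dimensional Brakke flow, and let $\Sigma(t)$ be the time $t$ slice of its spacetime support. Then $\HH^d\llcorner\Sigma(t)\le\mu_t$ for almost every $t$.
\end{proposition}

\begin{proposition}\label{one-flow}
Suppose that $\mu\in\Bb$ has support $\partial W$ and that $\Theta_\mu<2$ at all times $t<b$. Then $\Theta_{\mu'}\le\Theta_\mu$ at all times $t\le b$, for every $\mu'\in\Bb$.
\end{proposition}

Finally, we state what we need about mean convex flows.

\begin{proposition}\label{mean-convex}
Let $L$ be a compact region with smooth, strictly mean convex boundary in a closed Riemannian $(d+1)$-manifold, and let $L(\sigma)$ be its level set flow.
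\begin{enumerate}[\upshape(1)]
\item The sets $L(\sigma)$ decrease, and the boundaries $\partial L(\sigma)$ with $0\le\sigma<T$ partition $L\setminus L(T)$. With multiplicity one, the boundaries form a unit-regular Brakke flow.
\item Every singularity has convex type in the sense of \cite[\S2]{W13}. In particular, its tangent flows are multiplicity-one shrinking cylinders $\Ss^k\times\RR^{d-k}$ with $k\ge1$.
\item Let $Y$ be a smooth, compact domain such that, for $0\le\sigma\le T$, the flow is smooth near $\partial Y$ and transverse to it. If all singularities in $Y$ up to time $T$ have density $\le d_m$, where $m\le d$, then $(Y\setminus L(T),\,Y\setminus L)$ is $m$-connected.
\end{enumerate}
\end{proposition}

Assertions (1) and (2) are from \cite{W00,W03,HH}. Given those, (3) is Theorem~5.2 of \cite{W13} combined with Proposition~4.3 of that paper.

\section{The Main Theorem}

A pair $(A,A')$ of spaces is called {\em $m$-connected} if, for each $k\le m$, every map $F:(\BB^k,\partial\BB^k)\to(A,A')$ can be deformed through maps of pairs to a map into $A'$.

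\begin{theorem}\label{main}
Let $0\le a<b$ and $2\le m\le n+1$. Suppose that every flow in $\Bb$ has Gaussian density less than $d_{m-1}$ at every point with $a\le t<b$. Then the pair $(W[a,b],W[a])$ is $m$-connected.
\end{theorem}

Theorem~\ref{intro-main} follows by taking $m=k+1$. The proof occupies the next three sections.

\begin{remark}
By Proposition~\ref{one-flow}, it is enough to check the hypothesis for a single flow with support $\partial W$, unless that flow has a density $\ge2$ before time $a$. If $K$ is mean convex, all densities are among $1,d_1,d_2,\dots$, so ``less than $d_{m-1}$'' means ``at most $d_m$''. In that case Theorem~\ref{main} is \cite[Theorem~3.1]{W13} for smooth initial data.
\end{remark}

\begin{remark}\label{noncompact}
If $N$ is not compact, the level set flow of $M$ still stays in a compact set up to time $b$ \cite{I92,HW-avoid}. Take a smooth, compact domain $N_0$ with that set in its interior, make the metric a product near $\partial N_0$, and double both $N_0$ and $K\cap N_0$. Let $W_0$ be the part of $W$ over $N_0$. The pair $(W_0[a,b],W_0[a])$ is a retract of the corresponding pair for the double, so it is $m$-connected if that one is. Outside $N_0$, the set $W[a,b]$ is the product of its time $a$ slice with $[a,b]$. Thus $(W[a,b],W[a])$ is, up to homotopy, a pushout of $(W_0[a,b],W_0[a])$, and it too is $m$-connected.
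\end{remark}

\section{Flows of Complete Graphs}

We write $(x,\zeta)$ for points of $N\times\RR$. The following lemma is a version of the construction in \cite{SS,Ma}. Its gradient estimate is of the type introduced in \cite{EH}.

\begin{lemma}\label{graphs}
For $0\le s\le2s_0$ there are functions $w_s:N\times[0,b]\to[-\infty,0)$ with these properties.
\begin{enumerate}[\upshape(1)]
\item The function $e^{w_s}$ is continuous and equals $(\phi-s)_+$ at time $0$. Where $w_s$ is finite it is smooth, and its graphs $G_s(t)$ move by mean curvature.
\item The functions $w_s$ decrease as $s$ increases, and $e^{w_s}\to e^{w_0}$ uniformly as $s\to0$.
\item We have $\{u>s\}\subset\{w_s>-\infty\}\subset\{u\ge s\}$, and $\{w_0>-\infty\}=W[0,b]$.
\item The area of $G_s(t)$ in any slab of height $1$, and all the numbers $\Phi(\HH^{n+1}\llcorner G_s(t);y,\tau)$, are bounded independently of $s$ and $t$.
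\end{enumerate}
\end{lemma}

\begin{proof}
For $s>0$ and small $\eps>0$, let $w$ solve graphical mean curvature flow on all of $N$, with initial values determined by $e^w-\eps^2e^{-w}=\phi-s$. Then $w<0$, and $|\nabla w|\le Ce^{-w}$ at time $0$. Let $\gamma=(1+|\nabla w|^2)^{-1/2}$ be the vertical component of the unit normal $\mathbf n$. On the moving graph,
\[
 (\partial_t-\Delta)\zeta=0,\qquad
 (\partial_t-\Delta)\gamma=(|A|^2+\Ric(\mathbf n,\mathbf n))\gamma\ge-\Lambda\gamma
\]
for a constant $\Lambda$. Initially $\gamma\ge ce^\zeta\ge ce^{R}(1+\zeta-R)$ for every $R\in\RR$. By the maximum principle, $e^{\Lambda t}\gamma\ge ce^R(1+\zeta-R)$ for all $t$. Taking $R=\zeta$ gives $|\nabla e^w|\le C$ on $N\times[0,b]$, with $C$ independent of $s$ and $\eps$.

So the solution exists on $[0,b]$. Comparison with small shrinking spheres shows that the functions $e^w$ are also equicontinuous in $t$. They are monotone in $\eps$ and in $s$. Define $w_s$ by letting $\eps\to0$, and $w_0$ by then letting $s\to0$. Where the limit is finite, the convergence is smooth by interior estimates. This proves (1) and (2).

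The level sets of $\phi$ have bounded area, so the initial graphs have bounded area in slabs. The bound persists, by Brakke's inequality with the test functions $\exp(-\sqrt{1+(\zeta-\zeta_0)^2})$. The surfaces $G_s(0)=\{\phi-e^\zeta=s\}$ are uniformly smooth, so \eqref{huisken} gives the rest of (4).

For (3), let $s>0$ and let $(x,t)$ be a boundary point of the open set $\{w_s>-\infty\}$. We claim that $u(x,t)=s$. This is clear if $t=0$. Otherwise, take $(x_i,t_i)\to(x,t)$ with $\zeta_i=w_s(x_i,t_i)$ finite. Then $\zeta_i\to-\infty$. The flows $G_s$, translated by $-\zeta_i$, converge along a subsequence to a Brakke flow that starts from $\{\phi=s\}\times\RR$ and has $(x,0,t)$ in its support. The claim follows from \eqref{stay}.

Thus $\{w_s>-\infty\}$ either contains or is disjoint from each component of $\{u\ne s\}$. Each component reaches time $0$ by Proposition~\ref{timelike}, so the inclusions follow from the initial condition. The last assertion of (3) follows by letting $s\to0$.
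\end{proof}

The limits of our auxiliary flows will be of two kinds, treated in the next two lemmas.

\begin{lemma}\label{wall}
Let $\nu$ be a Brakke flow in $N\times\RR$ that starts from $M\times\RR$ and is supported in $\partial W\times\RR$. Then there is a $\mu\in\Bb$ such that $\Theta_\nu(x,\zeta,t)=\Theta_\mu(x,t)$ at all points. Moreover, some flow in $\Bb$ has support $\partial W$.
\end{lemma}

\begin{proof}
Translate $G_{1/i}$ upward by $i$ and pass to a limit flow $\nu'$. (Since $b$ is arbitrary, we may take $\nu'$ to be defined for all $t\ge0$.) By Lemma~\ref{graphs}(2) and (3), its support lies in $\partial W\times\RR$. If $(x,t)\in\partial W$, then $w_{1/i}(x,t)=-\infty$, while at any fixed nearby point of $W$ the values $w_{1/i}$ stay bounded. By the intermediate value theorem, the support of $\nu'$ is all of $\partial W\times\RR$. Proposition~\ref{support} now shows that, for almost every $t$, the product of the slice $(\partial W)(t)$ with $[0,1]$ has finite $\HH^{n+1}$ measure. Hence $(\partial W)(t)$ has volume $0$ in $N$.

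By the area formula, the tangent planes of $\nu_t$ are then vertical almost everywhere, for almost every $t$. So $H\cdot\partial_\zeta=0$, and the first variation formula for the field $\psi\,\partial_\zeta$ gives $\int\partial_\zeta\psi\,d\nu_t=0$ for all test functions $\psi$. That is, $\nu_t$ is invariant under vertical translation.

Fix a smooth, compactly supported $\beta(\zeta)\ge0$ with integral $1$, and set $\mu_t(\psi)=\nu_t(\psi\beta)$. As in \cite[\S8]{I94}, $\mu$ is a Brakke flow, and $\nu_t=\mu_t\times\mathcal L^1$ for almost every $t$. This proves the first assertion. Applying it to $\nu'$ proves the second.
\end{proof}

\begin{lemma}\label{cap}
A Brakke flow $\nu$ that starts from $G_0(0)$ and is supported in the graph of $w_0$ has Gaussian density at most $1$ everywhere.
\end{lemma}

\begin{proof}
For almost every $t$, the constancy theorem shows that $\nu_t$ is the area measure of $G_0(t)$ times a locally constant multiplicity. Since $G_0$ is a smooth flow, Brakke's inequality says that this multiplicity is nonincreasing in $t$ over each small cylinder in $W$. Following the paths of Proposition~\ref{timelike} back to time $0$, we see that it is at most $1$.
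\end{proof}

\section{A Mean Convex Flow in One More Dimension}\label{aux}

Fix $0<a<b$ and let $T=b-a$. The construction depends on three parameters,
\[
   0<s\le s_0,\qquad \lambda\ge1,\qquad 0<\delta\le1/\lambda .
\]
Constants $C$ will not depend on them.

We first flatten the bottom of $G_s(a)$. Let $f=\eta(w_s(\cdot,a))$, where $\eta$ is smooth, $0\le\eta'\le1$, $\eta(\zeta)=\zeta$ for $\zeta\ge-\lambda(T+5)$, and $\eta$ is constant for $\zeta\le-\lambda(T+5)-1$. Then $f$ is a smooth, negative function on all of $N$, and $f\ge w_s(\cdot,a)$.

Fix a smooth, nondecreasing function $\chi_1$ with $\chi_1(z)=0$ for $z\le0$ and $\chi_1(z)=1$ for $z\ge1$. Let $\chi=\delta+(1-\delta)\chi_1$. We let the graph $\{z=f(x)\}$ move in $N\times\RR$ with velocity
\[
   v=\chi(z)H+\lambda\,\partial_z^\perp .
\]
Thus the surface is carried upward at speed $\lambda$. Each part of it is nearly frozen until it reaches height $0$, and above height $1$ it also moves by mean curvature.

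To define this motion past singularities, let $g$ be the product metric on $N\times\RR$, let $h(z)$ satisfy $h'=-\lambda/\chi$, and give $N\times\RR\times\Ss^1$ the metric
\[
   \hat g=\chi^{-1}g+e^{2h}\chi^{n+1}\,d\omega^2 .
\]
The $\hat g$-area of $\Sigma\times\Ss^1$ is $2\pi\int_\Sigma e^h$, so its mean curvature vector is $\chi(H-\nabla^\perp h)=v$. On the graph of $f$ we have $\chi=\delta$, and so $v$ points strictly upward if $\delta$ is small.

Let $Z=\lambda(T+7)$, and alter $h$ above height $Z+1$ so that $h'(Z+2)=0<h'(Z+3)$. Then
\[
  L=\{f(x)\le z\le Z+3\}\times\Ss^1
\]
is compact and strictly mean convex. We may regard it as lying in a closed manifold, so that Proposition~\ref{mean-convex} applies. Its flow $L(\sigma)$ is $\Ss^1$-invariant. By comparison with horizontal slices, it contains $\{\lambda\sigma\le z\le Z+2\}\times\Ss^1$ for $\sigma\le T$. For $0\le\sigma\le T$, define open sets $V(\sigma)\subset N\times\RR$ by
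\[
   V(\sigma)\times\Ss^1=\{z<Z+1\}\setminus L(\sigma).
\]
We call $\sigma\mapsto\partial V(\sigma)$ the {\em auxiliary flow}. Its singularities and densities are by definition those of $\partial L(\sigma)$.

We will often use the moving coordinate $\zeta=z-\lambda\sigma$, which is $\le0$ on $\partial V(\sigma)$. Let $\nu_\sigma$ be $\HH^{n+1}\llcorner\partial V(\sigma)$, written in the coordinates $(x,\zeta)$. For test functions $\psi\ge0$ we have, in the integrated sense,
\begin{equation}\label{brakke}
 \frac{d}{d\sigma}\int\psi\,d\nu_\sigma\le
 \int\Bigl(\chi(\zeta+\lambda\sigma)\bigl(-\psi|H|^2+\nabla\psi\cdot H\bigr)+\partial_\sigma\psi\Bigr)\,d\nu_\sigma .
\end{equation}
Indeed, Brakke's inequality for $\hat g$, applied to $e^{-h}\psi$, has integrand $-\psi\,v\cdot H+\nabla\psi\cdot v+\partial_\sigma\psi$ in the coordinates $(x,z)$. After the change of coordinates, the terms containing $\lambda$ add up to $-\lambda(\Div_S(\psi\partial_z)+\psi\,\partial_z\cdot H)$, where $S$ is the tangent plane. This has integral $0$.

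Since $\chi\le1$, the test functions used for Lemma~\ref{graphs}(4) give
\begin{equation}\label{area}
   \nu_\sigma(N\times[\zeta_0,\zeta_0+1])\le C\quad\text{for all $\zeta_0$ and all $\sigma\le T$.}
\end{equation}

\begin{lemma}\label{frozen}
Given $s$ and $\lambda$, we can choose $\delta$ and a smooth, compact domain $Y\subset\{z<Z+1\}$ so that for $0\le\sigma\le T$:
\begin{enumerate}[\upshape(1)]
\item The auxiliary flow has no singularities in $\{z\le-1\}$.
\item It is smooth near $\partial Y$ and transverse to $\partial Y$.
\item $Y$ contains $N\times[-\lambda,\lambda T]$, and $w_s(x,a)>-\infty$ whenever $(x,z)\in Y$ and $z\le-2\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma\le\sigma_0$, in the region $\zeta<-\lambda\sigma_0$, the measures $\nu_\sigma$ form an ordinary unit-regular Brakke flow with time variable $\delta\sigma$. Its initial surface is smooth and independent of $\delta$. Use \eqref{area} and the local regularity theorem \cite{W05}, in the form that holds up to a smooth initial surface (see also \cite[Theorem~1.5]{INS}). They show that for small $\delta$, the part of $\partial V(\sigma)$ in $\{z\le-1\}$ is smooth and is as $C^1$-close as we wish to the graph of $f+\lambda\sigma$. This gives (1).

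Let $\Omega=\{f\ge-c\}$, where $-c$ is a regular value of $f$ and $\lambda(T+3)<c<\lambda(T+4)$. On $\Omega$ we have $w_s(\cdot,a)=f$. Choose $Y$ with
\[
 (\Omega\times[-Z,Z])\cup(N\times[-\lambda,Z])\subset Y\subset(\Omega\times(-\infty,Z+1))\cup(N\times(-2\lambda,Z+1)).
\]
Then (3) holds. Outside the interior of $\Omega$ we have $f+\lambda\sigma<-3\lambda$. So for small $\delta$, the surface $\partial V(\sigma)$ meets $\partial Y$ only in $\partial\Omega\times(-Z,-2\lambda)$. There it is a smooth graph and $\partial Y$ is vertical, which gives (2).
\end{proof}

From now on $\delta$ and $Y$ are determined by $s$ and $\lambda$ as in the lemma. We call $(x,\zeta)$ {\em admissible} if $-\lambda(T+4)\le\zeta\le0$. Within distance $\lambda$ of an admissible point, $\nu_0$ agrees with $G_s(a)$. The {\em local time} at height $\zeta$ is
\[
   t(\zeta,\sigma)=a+(\sigma+\zeta/\lambda)_+=a+z_+/\lambda\in[a,b].
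\]
The next lemma says that Huisken's monotonicity nearly holds with respect to local time.

\begin{lemma}\label{monotone}
Let $\lambda$ be sufficiently large, let $y=(x,\zeta)$ be admissible, and let $0\le\sigma_1\le\sigma_2\le T$ and $0<\tau_2\le1$. Put $t_j=t(\zeta,\sigma_j)$. Then
\[
 \Phi(\nu_{\sigma_2};y,\tau_2)\le\Phi(\nu_{\sigma_1};y,\tau_1)+C\bigl(\sqrt{t_2-t_1}+\lambda^{-1/2}\bigr)
\]
for some $\tau_1\ge\tau_2$ with $|\tau_1-\tau_2-(t_2-t_1)|\le C/\lambda$.
\end{lemma}

\begin{proof}
Let $\bar z=\zeta+\lambda\sigma$ and $\bar\chi=\chi(\bar z)$. Let $\tau(\sigma)=\tau_2+\int_\sigma^{\sigma_2}\bar\chi$ and $\tau_1=\tau(\sigma_1)$. The estimate on $\tau_1$ holds because $\delta\le1/\lambda$.

Write $\rho=\rho_{y,\tau(\sigma)}$ and $r=|p-y|$, and let $D$ be the Euclidean gradient. Apply \eqref{brakke} to $\rho$, and add the first variation formula for the field $\chi D\rho$. The second fundamental form of $N\times\RR$ contributes at most $C\chi|D\rho|$. Since
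\[
  -\rho|H|^2+2D\rho\cdot H\le\frac{|D^\perp\rho|^2}{\rho},\qquad
  \Div_SD\rho+\frac{|D^\perp\rho|^2}{\rho}=\partial_\tau\rho,
\]
we obtain
\[
 \frac{d}{d\sigma}\int\rho\,d\nu_\sigma\le\int J\,d\nu_\sigma,\qquad
 J=|\chi-\bar\chi|\,|\partial_\tau\rho|+C(|\chi'|+\chi)|D\rho| .
\]
We estimate $J$ in two ways, using $(r/\sqrt\tau)^j\rho\le C_j\,\rho_{y,2\tau}$.

First, $\chi\ge0$ and $|\chi''|\le C$, so $\sqrt\chi$ is uniformly Lipschitz. Hence $|\chi-\bar\chi|\le Cr(\sqrt{\bar\chi}+r)$ and $|\chi'|+\chi\le C(\sqrt{\bar\chi}+r)$. Also $\tau\ge(\sigma_2-\sigma)\bar\chi$, because $\bar\chi$ is nondecreasing in $\sigma$. Thus
\begin{equation}\label{J1}
   J\le C\bigl(\sqrt{\bar\chi/\tau}+1\bigr)\rho_{y,2\tau}\le C\bigl((\sigma_2-\sigma)^{-1/2}+1\bigr)\rho_{y,2\tau}.
\end{equation}
Second, if $\bar z\le-1$, then $\chi\equiv\delta$ where $r<|\bar z|$. So $|\chi-\bar\chi|+|\chi'|\le Cr^2/\bar z^2$ and $\chi\le\delta+r^2/\bar z^2$. Since $\delta(\sigma_2-\sigma)\le\tau\le T+1$,
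\begin{equation}\label{J2}
   J\le C\bigl(\bar z^{-2}+\sqrt\delta\,(\sigma_2-\sigma)^{-1/2}\bigr)\rho_{y,2\tau}.
\end{equation}

Let $E$ be the supremum of $\Phi(\nu_\sigma;y,\tau)$ over all $\sigma\le T$ and $\tau>0$. It is finite, since for fixed parameters $\partial L(\sigma)$ is a compact Brakke flow with smooth initial surface and so has bounded area ratios. We integrate \eqref{J2} over the times at which $\bar z\le-1$, noting that $d\bar z=\lambda\,d\sigma$. The remaining times form an interval that ends at $\sigma_2$ and has length at most $t_2-t_1+1/\lambda$; there we integrate \eqref{J1}. The result is
\begin{equation}\label{with-E}
 \Phi(\nu_{\sigma_2};y,\tau_2)\le\Phi(\nu_{\sigma_1};y,\tau_1)+CE\bigl(\sqrt{t_2-t_1}+\lambda^{-1/2}\bigr).
\end{equation}

It remains to bound $E$. Fix a small $\eps>0$. By \eqref{area}, $\Phi(\nu_\sigma;y,\tau)\le C_\eps$ whenever $\tau\ge\eps/2$. If $\tau_2<\eps/2$, apply \eqref{with-E} with $t_1=t_2-\eps$ when $t_2-a\ge\eps$, and with $\sigma_1=0$ otherwise. In the first case $\tau_1\ge\eps/2$ for large $\lambda$. In the second, $\Phi(\nu_0;y,\tau_1)\le C$ by Lemma~\ref{graphs}(4) and \eqref{area}. Hence
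\[
   E\le C_\eps+CE(\sqrt\eps+\lambda^{-1/2}),
\]
which bounds $E$ once $\eps$ is small and $\lambda$ is large.
\end{proof}

We now let $\lambda\to\infty$. Consider a sequence of auxiliary flows $\nu^i$ with $s_i\to s\in[0,s_0]$ and $\lambda_i\to\infty$. Let $y_i=(x_i,\zeta_i)$ be an admissible point of the $i^{\rm th}$ surface at a time $\sigma_i\le T$. After passing to a subsequence, $x_i\to x$ and $t(\zeta_i,\sigma_i)\to t\in[a,b]$, and we are in one of two cases.
\begin{itemize}
\item In the {\em cap case}, $\zeta_i\to\zeta\in\RR$. We put $c_i=0$ and $y=(x,\zeta)$.
\item In the {\em wall case}, $\zeta_i\to-\infty$. We put $c_i=\zeta_i$ and $y=(x,0)$.
\end{itemize}
For $0\le t'<t$ and large $i$, let $\mu^i_{t'}$ be the vertical translate by $-c_i$ of
\[
 \begin{cases}
   \HH^{n+1}\llcorner G_{s_i}(t') &\text{if $t'\le a$,}\\
   \nu^i_\sigma,\ \text{where $t(\zeta_i,\sigma)=t'$,} &\text{if $t'>a$.}
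 \end{cases}
\]

\begin{lemma}\label{limit}
A subsequence of the $\mu^i$ converges on $[0,t)$ to a Brakke flow $\mu^\infty$, which we extend by $0$. It starts from $G_s(0)$ in the cap case and from $\{\phi=s\}\times\RR$ in the wall case. If the $i^{\rm th}$ auxiliary flow has density $\ge\theta$ at $(y_i,\sigma_i)$ for every $i$, then $\Theta_{\mu^\infty}(y,t)\ge\theta$.
\end{lemma}

\begin{proof}
On $[0,a]$ the $\mu^i$ are Brakke flows. For $t'\ge a+\eps$ we have $\chi=1$ within vertical distance $\lambda_i\eps-1$ of $y_i$, so they are Brakke flows there too. By \eqref{area} and Lemma~\ref{graphs}(4), a subsequence converges on both time intervals.

If $t>a$, we must check that mass is not gained at time $a$. Let $\psi\ge0$ be a compactly supported $C^2$ function, and let $t'>a$. Integrate \eqref{brakke} from $\sigma=0$, using $-\psi|H|^2+\nabla\psi\cdot H\le|\nabla\psi|^2/4\psi$. The maximum of $\chi$ on the translated support of $\psi$ has time integral at most $t'-a+C_\psi/\lambda_i$. So for large $i$,
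\[
   \mu^i_{t'}(\psi)\le\mu^i_a(\psi)+C_\psi\,(t'-a+1/\lambda_i).
\]
Hence the limit is a Brakke flow on all of $[0,t)$. The initial surfaces converge smoothly to the stated limits.

Any tangent flow to the auxiliary flow is a multiplicity-one plane or cylinder that is invariant in the $\Ss^1$ direction, and $\hat g$ is conformal to $g$ in the other directions. So there are $\sigma_i'\in[\sigma_i-1/i,\sigma_i]$ and $\tau_i\le1/i$ with
\[
   \Phi(\nu^i_{\sigma_i'};y_i,\tau_i)\ge\theta-1/i .
\]
If $t>a$, use Lemma~\ref{monotone} to go back to local time $t-r^2>a$. If $t=a$, use it to go back to $\sigma=0$, and then apply \eqref{huisken} to $G_{s_i}$ on $[a-r^2,a]$. In either case, letting $i\to\infty$ gives
\[
    \theta\le e^{Cr^2}\Phi(\mu^\infty_{t-r^2};y,r^2)+Cr
\]
for all small $r$. Now let $r\to0$.
\end{proof}

\begin{lemma}\label{confine}
For each $s\in(0,s_0]$ there is a $\lambda(s)$ with the following property. If $\lambda\ge\lambda(s)$, and if $(x,\zeta)$ is an admissible point of the auxiliary surface at time $\sigma\le T$, then
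\[
   w_{2s}(x,t)<\zeta<w_{s/2}(x,t),\qquad\text{where $t=t(\zeta,\sigma)$.}
\]
\end{lemma}

\begin{proof}
Suppose the inequalities fail at points $(y_i,\sigma_i)$, with $s_i=s$ and $\lambda_i\to\infty$. By Lemma~\ref{limit} with $\theta=1$, the point $(y,t)$ is in the support of $\mu^\infty$. By \eqref{stay}, $u(x,t)\ge s$, so $w_{s/2}(x,t)$ is finite.

In the wall case, \eqref{stay} gives $u(x,t)=s$, so $w_{2s}\equiv-\infty$ near $(x,t)$. Since $\zeta_i\to-\infty$, both inequalities hold for large $i$, a contradiction.

In the cap case, note that the function $\phi-e^\zeta$ equals $s$ on $G_s(0)$. It is $\le s/2$ on each upward translate of $G_{s/2}(0)$, and $\ge2s$ on each downward translate of $G_{2s}(0)$. So each of those translates, including the trivial ones, is at positive distance from $G_s(0)$. By Proposition~\ref{avoidance}, $(y,t)$ lies on none of their flows. Thus $w_{2s}(x,t)<\zeta<w_{s/2}(x,t)$, and by continuity the inequalities again hold for large $i$.
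\end{proof}

\begin{proposition}\label{density}
Suppose that every flow in $\Bb$ has density less than $d_{m-1}$ at all points with $a\le t\le b$. Then there is an $s_1\in(0,s_0]$ such that, if $s\le s_1$ and $\lambda\ge\max\{\lambda(s),1/s\}$, every singularity of the auxiliary flow has density $\le d_m$.
\end{proposition}

\begin{proof}
The singularities are cylindrical. So if the proposition fails, there are $s_i\to0$ and $\lambda_i\ge\max\{\lambda(s_i),1/s_i\}$, and singular points $(y_i,\sigma_i)$ of density $\ge d_{m-1}$. By Lemma~\ref{frozen}(1), $\zeta_i\ge-\lambda_iT-1$. Hence $y_i$ is admissible, and so is every point of the surface within distance $\lambda_i$ of it. Lemma~\ref{limit} gives a flow $\mu^\infty$ with density $\ge d_{m-1}$ at a time $t\in[a,b]$.

Each point $(x',\zeta',t')$ in the support of $\mu^\infty$ is a limit of points $(x_i',\zeta_i'-c_i,t_i')$ such that
\[
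    w_{2s_i}(x_i',t_i')\le\zeta_i'\le w_{s_i/2}(x_i',t_i').
\]
For points of the graphs $G_{s_i}$ this is Lemma~\ref{graphs}(2). For points of the auxiliary flows it is Lemma~\ref{confine}, since local time varies by $O(1/\lambda_i)$ over bounded ranges of $\zeta$.

Recall that $e^{w_s}\to e^{w_0}$ uniformly. In the cap case it follows that $\mu^\infty$ is supported in the graph of $w_0$, which contradicts Lemma~\ref{cap}. In the wall case, the second inequality shows that $(x_i',t_i')\in W$. The first shows that $w_0(x',t')=-\infty$, that is, $(x',t')\notin W$. So $\mu^\infty$ is supported in $\partial W\times\RR$, and Lemma~\ref{wall} contradicts the hypothesis.
\end{proof}

\section{Proof of the Main Theorem}

Let $k\le m$ and let $F:(\BB^k,\partial\BB^k)\to(W[a,b],W[a])$ be continuous. Since $W$ is open, we can push $F$ slightly back in time, away from $t=b$. So after decreasing $b$, we may assume that the density bound holds on the closed interval $[a,b]$. We may also assume that $a>0$, because the flow is smooth for a short time and $W$ is a product during that time. Thus Section~\ref{aux} applies.

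By Proposition~\ref{timelike}, there is a compact set $P\subset W[a,b]$ that contains the image of $F$, and each point of which can be joined within $P$ to $W[a]$. Choose $s\le s_1$ with $u>2s$ on $P$. Choose $R>0$ with $w_{2s}>-R$ on $P$. Then choose $\lambda\ge\max\{\lambda(s),1/s,R\}$ so large that
\begin{equation}\label{room}
   w_{2s}(x,\max\{a,t-\eps\})>-R\quad\text{for $(x,t)\in P$ and $0\le\eps\le R/\lambda$.}
\end{equation}

By Propositions~\ref{density} and~\ref{mean-convex}(3), and by Lemma~\ref{frozen}(2), the product of the pair
\[
    (A,A'):=(Y\cap V(T),\ Y\cap V(0))
\]
with $\Ss^1$ is $m$-connected. Hence so is $(A,A')$. We will factor $F$ through this pair, up to homotopy, by means of the maps
\[
   \ell(x,t)=(x,\ \lambda(t-a)-R),\qquad \Pi(x,z)=(x,\ a+z_+/\lambda).
\]

First we check that $\Pi$ maps $(A,A')$ into $(W[a,b],W[a])$. Let $(x,z)\in A$.
\begin{itemize}
\item If $z\le-2\lambda$, then $w_s(x,a)>-\infty$ by Lemma~\ref{frozen}(3), so $\Pi(x,z)\in W[a]$.
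\item If $z>-2\lambda$ and $(x,z)\in V(0)$, then $z<f(x)=w_s(x,a)<0$, so again $\Pi(x,z)\in W[a]$.
\item Otherwise $(x,z)\in\partial V(\sigma)$ for some $\sigma<T$, and $(x,z-\lambda\sigma)$ is admissible. By Lemma~\ref{confine}, $w_{s/2}$ is finite at $\Pi(x,z)$, so $\Pi(x,z)\in W[a,b]$.
\end{itemize}

Next we check that $\ell\circ F$ maps $(\BB^k,\partial\BB^k)$ into $(A,A')$. We have $\ell(P)\subset N\times[-\lambda,\lambda T]\subset Y$. If $(x,a)\in P$, then $-R<w_{2s}(x,a)\le f(x)$, so $\ell(x,a)\in V(0)$. For any $(x,t)\in P$, the point $\ell(x,t)$ has moving coordinate $\zeta\in[-\lambda T-R,-R]$ at time $\sigma=T$, and local time $\max\{a,t-R/\lambda\}$. By \eqref{room} and Lemma~\ref{confine}, it is not on $\partial V(T)$. Each point of $\ell(P)$ is joined within $\ell(P)$ to a point of $V(0)\subset V(T)$. Therefore $\ell(P)\subset V(T)$.

Since $(A,A')$ is $m$-connected, $\ell\circ F$ can be deformed into $A'$ through maps of pairs. Composing with $\Pi$ deforms $\Pi\circ\ell\circ F$ into $W[a]$. Finally, $\Pi(\ell(x,t))=(x,\max\{a,t-R/\lambda\})$. So by \eqref{room}, $\Pi\circ\ell\circ F$ is homotopic to $F$ in $(W[a,b],W[a])$. This proves Theorem~\ref{main}. \qed

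\section{The Topology of the Moving Hypersurfaces}\label{track-section}

We now allow $N$ to be noncompact again. In that case we take $\phi$ to be a smooth defining function for $K$ that is locally constant and nonzero outside a compact set. The sets
\[
    S_s=\{|u|<s\}
\]
are open neighborhoods of the level set flow $\{u=0\}$ of $M$, and they shrink to it as $s\to0$. For small $s$, the slice $S_s[0]$ is a tubular neighborhood of $M$.

\begin{theorem}\label{track}
Let $0\le a<b$ and $2\le m\le n+1$. Suppose that every Brakke flow starting from $M$ has density less than $d_{m-1}$ at all points with $a\le t\le b$. Then $(S_s[a,b],S_s[a])$ is $m$-connected for all sufficiently small $s>0$.
\end{theorem}

\begin{proof}
The function $s^2-u^2$ solves the level set equation, so $S_s$ is the set $W$ associated to the region $\{|\phi|\ge s\}$. A flow in the corresponding class $\Bb$ is a sum of two Brakke flows with disjoint supports, starting from $\{\phi=s\}$ and $\{\phi=-s\}$.

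As $s\to0$, those two hypersurfaces converge smoothly to $M$. By \eqref{huisken}, the densities of their flows are uniformly close to $1$ for small times. By compactness and upper semicontinuity, their densities in $[a,b]$ are then less than $d_{m-1}$ for small $s$. Now apply Theorem~\ref{main}.
\end{proof}

\section{Hypersurfaces of Low Entropy}

In this section $n\ge2$, and $M$ is a smooth, closed, connected, embedded hypersurface of $\RR^{n+1}$. Its entropy is
\[
   \Ee(M)=\sup_{y,\tau}\Phi(\HH^n\llcorner M;y,\tau).
\]
By Huisken's monotonicity, it bounds the densities of every Brakke flow starting from $M$.

\begin{theorem}\label{filling}
Suppose that $1\le k\le n-1$ and $\Ee(M)\le d_k$. Then $M$ is a subspace of a space $S$ such that $(S,M)$ is $(k+1)$-connected and the fundamental class $[M]$ is zero in $H_n(S;\mathbf Z)$.
\end{theorem}

\begin{proof}
We may assume that $\Ee(M)<d_k$. Indeed, a round sphere has entropy $d_n<d_k$. If $M$ is not a self-shrinker up to translation and scaling, then flowing for a short time lowers its entropy, because the supremum defining entropy is attained \cite[Lemma~7.7]{CM}. If $M$ is a self-shrinker other than a round sphere, then a small perturbation lowers its entropy \cite[Lemma~1.2]{CIMW}.

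Take $\phi$ positive inside $M$ and equal to $-1$ outside a large ball. Choose $b$ so large that $u(\cdot,b)\equiv-1$, and let $S=S_s[0,b]$ with $s$ small. By Theorem~\ref{track}, $(S,M)$ is $(k+1)$-connected.

Let $\tilde u$ be a smooth function with $|\tilde u-u|<s/2$ and $\tilde u(\cdot,0)=\phi$, and let $c\in(-s/2,s/2)$ be a regular value. Then $\{\tilde u=c\}$ is a compact, oriented manifold in $S$. Its boundary is $\{\phi=c\}\times\{0\}$, which is homologous to $M$ in $S_s[0]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-homology}]
Let $k=\max\{j,n-j\}$, and suppose that $\Ee(M)\le d_k$. With coefficients in a suitable field, $H^j(M)\ne0$. By Poincar\'e duality there are classes $\alpha\in H^j(M)$ and $\beta\in H^{n-j}(M)$ with $\langle\alpha\cup\beta,[M]\rangle\ne0$. Both have degree at most $k$, so both extend to the space $S$ of Theorem~\ref{filling}. But $[M]$ vanishes in $S$, a contradiction.

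For sharpness, let $M_\eps$ be the boundary of the $\eps$-neighborhood of a round $\Ss^{n-k}$. It is diffeomorphic to $\Ss^{n-k}\times\Ss^k$, so $H_j(M_\eps)\ne0$. Fix a large $R$. At scales $\sqrt\tau\ge R\eps$, the Gaussian integrals of $M_\eps$ are at most $CR^{-k}$. At scales $\sqrt\tau\le R\eps$ they are at most $d_k+o(1)$ as $\eps\to0$, because $\eps^{-1}M_\eps$ converges smoothly, about any of its points, to $\Ss^k\times\RR^{n-k}$. Thus $\Ee(M_\eps)\to d_k$.
\end{proof}

The same argument applies to any nonzero product in $H^n(M)$ of classes of degree at most $k$. For example, every embedded $n$-torus in $\RR^{n+1}$ has entropy greater than $d_1$.

\begin{proof}[Proof of Theorem~\ref{intro-schoenflies}]
Apply Theorem~\ref{filling} with $k=n-1$, so that $(S,M)$ is $n$-connected. Since $[M]$ vanishes in $S$, it is the boundary of a class in $H_{n+1}(S,M)$. By the relative Hurewicz theorem \cite[Theorem~4.37]{Ha}, the map $\pi_{n+1}(S,M)\to H_{n+1}(S,M)$ is onto. Hence there is a map $\Ss^n\to M$ of degree one. A degree one map is surjective on the fundamental group and on homology, so $M$ is a homotopy sphere.

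The compact region bounded by $M$ is then simply connected by van Kampen's theorem, and acyclic by the Mayer--Vietoris sequence. If $n\ge5$, the $h$-cobordism theorem \cite[\S9]{Mi} shows that this region is diffeomorphic to a ball. By the disk theorem~\cite{Pa}, it is smoothly isotopic to a round ball. For $2\le n\le4$, the theorem is proved in \cite{BW17,BW22,CMS}.
\end{proof}

\section{Appendix}

Here we prove the three general facts about weak flows that were left over from Section~\ref{prelim}.

\begin{proof}[Proof of Proposition~\ref{timelike}]
The argument is from \cite{W95}. Let $U$ be the set of points of $\{u>s\}$ that can be reached by such paths. It is open. A compact smooth flow that starts in $U$ avoids the weak set flow $\{u\le s\}$, and so it stays in $U$. Thus the complement of $U$ is a weak set flow starting from $\{\phi\le s\}$. Since $\{u\le s\}$ is the biggest such flow, $U=\{u>s\}$. For $\{u<s\}$, replace $u$ by $-u$.
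\end{proof}

\begin{proof}[Proof of Proposition~\ref{support}]
Let $t>0$ and let $Q\subset\Sigma(t)$ be compact. The density is at least $1$ on $Q$, and area ratios are bounded. So \eqref{huisken} gives $\mu_{t-r^2}(\BB(y,Cr))\ge cr^d$ for all $y\in Q$ and all small $r$. Take a maximal disjoint family of such balls and let $r\to0$. This gives $\HH^d(Q)\le C\mu_{t-}(Q)$, where $\mu_{t-}$ is the limit from the left.

For almost every $t$, we have $\mu_{t-}=\mu_t$, and $\mu_t$ is $\HH^d$ times a positive integer multiplicity on a rectifiable set. The part of $\Sigma(t)$ outside that set is $\mu_t$-null, and hence $\HH^d$-null. The proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{one-flow}]
Let $t_1\in(0,\infty]$ be the first time at which $\mu'$ has a point of density $\ge2$. By \eqref{huisken}, the multiplicity of $\mu'_t$ at a point with a tangent plane is at most the Gaussian density there. So for almost every $t<t_1$ the multiplicity is $1$, and Proposition~\ref{support} gives
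\[
   \mu'_t\le\HH^n\llcorner(\partial W)(t)\le\mu_t .
\]
The density at a point depends only on earlier times, so $\Theta_{\mu'}\le\Theta_\mu$ at all times $t\le t_1$. Since $\Theta_\mu<2$ before time $b$, it follows that $t_1\ge b$.
\end{proof}

\end{document}
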